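\documentclass[11pt,centertags]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\inner}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Minvol}{Minvol}
\DeclareMathOperator{\Minent}{Minent}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\bary}{bar}

\begin{document}

\title[Minimal volume and straight simplices]{Minimal volume and straight simplices in nonpositively curved manifolds with negative Ricci curvature}
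\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov conjectured that a closed manifold of nonpositive curvature and negative Ricci curvature has positive simplicial volume. We do not settle the conjecture. We prove its consequences for amenable covers and for collapse with a lower Ricci bound, in all dimensions, assuming negative Ricci curvature at just one point. We also show that the conjecture cannot be obtained by bounding the volumes of geodesic or center of mass simplices: in every dimension $n\geq 7$ there is a closed manifold satisfying its hypotheses in which these volumes are unbounded.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{simplicial volume} $\norm{M}$ of a closed oriented $n$-manifold is the infimum of $\sum|a_i|$ over the real singular cycles $\sum a_i\sigma_i$ in its fundamental class. Gromov \cite{Gro82} used it to bound Riemannian volume from below. Write $h(g)$ for the volume growth entropy, and set
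\[
\Minvol_{\Ric}(M)=\inf_{\Ric_g\geq-(n-1)}\Vol(g),\qquad
\Minent(M)=\inf_g h(g)\Vol(g)^{1/n}.
\]
Let $\Minvol(M)$ be the infimum of the volumes of metrics with $|K|\leq 1$. Then
\[
\Minvol(M)\geq\Minvol_{\Ric}(M)\geq\Big(\frac{\Minent(M)}{n-1}\Big)^n\geq c_n\norm{M}.
\]
In the opposite direction, his vanishing theorem gives $\norm{M}=0$ whenever $M$ has an amenable open cover of multiplicity at most $n$.

Positivity holds in negative curvature \cite{Gro82,IY82} and for locally symmetric spaces of noncompact type \cite{LS06,Buc07}. The expected common generalization is the following (see \cite{Sav82,CW17}).

\begin{conjecture}[Gromov]\label{conj}
If $M$ is closed, has nonpositive sectional curvature and has negative definite Ricci curvature, then $\norm{M}>0$.
\end{conjecture}

Connell and Wang proved this under the stronger condition $\Ric_{\lfloor n/4\rfloor+1}<0$, first assumed everywhere \cite{CW17} and then at one point \cite{CW18}. The conjecture is known in dimension three (see \cite{CW18}) and in dimension four, by Kim and Wan \cite{KW25} (see also \cite{CRW23}). Connell, Ruan and Wang conjecture that negative Ricci curvature at one point should be enough \cite{CRW23}.

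Conjecture \ref{conj} is neither proved nor disproved here. We ask which of its consequences can be established under the hypothesis as it stands, and whether the classical proof in negative curvature extends to that hypothesis.

\begin{defn}
Let $f:N\to M$ be continuous. A finite cover of $N$ by connected open sets $U$ is \emph{$f$-amenable} if each group $f_*\pi_1(U)<\pi_1(M)$ is amenable. Its \emph{multiplicity} is the largest number of its members with a common point.
\end{defn}

\begin{thm}\label{thm:main}
Let $M$ be a closed oriented $n$-manifold of nonpositive curvature whose Ricci tensor is negative definite at some point. Let $N$ be a closed oriented $n$-manifold and $f:N\to M$ a map of nonzero degree. Then:
\begin{enumerate}
\item $N$ has no $f$-amenable cover of multiplicity at most $n$;
\item $\Minvol_{\Ric}(N)\geq c(n)>0$;
\item if $\pi_1(M)$ embeds in $\GL_d$ of a field, then $\Minent(N)\geq c(n,d)>0$.
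\end{enumerate}
\end{thm}

Thus the vanishing theorem can never supply a counterexample to Conjecture \ref{conj}, even when it is applied to a manifold dominating $M$. Part (2) removes the $\lfloor n/4\rfloor$ restriction from the minimal volume statements of \cite[Section 7.3]{CW17}. Part (3) does the same for minimal entropy when the group is linear.

\begin{remark}
The closest earlier result is due to Cao, Cheeger and Rong \cite{CCR04}. They showed that if $N$ has an $F$-structure, then the universal cover of $M$ is covered by convex sets with Euclidean factors. This treats collapse with bounded sectional curvature. The idea of moving the fundamental class into minimal sets of isometries is theirs. We carry it out for arbitrary amenable covers, which is what a lower Ricci bound or an entropy bound provides.
\end{remark}

\begin{remark}
What is missing from Theorem \ref{thm:main} is the factor $|\deg f|$. Indeed, $\norm{M}>0$ is equivalent to an estimate $\Minvol_{\Ric}(N)\geq c(M)|\deg f|$ for all $f:N\to M$. One direction is Gromov's inequality above. The other follows from Gaifullin's realization of homology classes by finite covers of a fixed manifold \cite{Gai13}. Our proof gives no growth in the degree.
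\end{remark}

The argument also works below the top degree. For a unit vector $v$, let $R_v$ be the Jacobi operator, with the sign that makes it positive semidefinite. In nonpositive curvature, the condition $\Ric_{j+1}<0$ of \cite{CW17} says that $\dim\ker R_v\leq j$ for every $v$.

\begin{thm}\label{thm:lower}
Let $M$ be closed and nonpositively curved with $\Ric_{j+1}<0$, and let $p>j$. Suppose that $N$ is a closed oriented $p$-manifold and that $f:N\to M$ has $f_*[N]\neq0$ in $H_p(M;\R)$. Then the three conclusions of Theorem \ref{thm:main} hold with $p$ in place of $n$.
\end{thm}

For comparison, the bounded cohomology theorem of \cite{CW17} gives information of this kind in degrees $p\geq4j$.

We turn to the second question. In negative curvature, positivity follows from a uniform bound on the volumes of geodesic simplices \cite{IY82}. Whether such a bound persists in nonpositive curvature is left open in \cite[Section 2]{CW17}. For irreducible divisible convex projective domains, Tamburelli recently deduced a bound on projective simplices from the negativity of a Ricci tensor \cite{Tam26}. The Riemannian analogue is false.

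\begin{thm}\label{thm:example}
For every $n\geq7$ there is a closed oriented smooth Riemannian $n$-manifold $M$ with the following properties.
\begin{enumerate}
\item The Ricci tensor is negative definite everywhere. The curvature operator is nonpositive, and it is negative definite outside finitely many flat tori.
\item For all large $L$, the universal cover contains a geodesic $n$-simplex and a center of mass $n$-simplex, each of diameter $O(L)$ and of volume at least $cL^{n-6}$, where $c>0$ is fixed.
\end{enumerate}
\end{thm}

\begin{remark}
These manifolds have $\norm{M}>0$ by \cite{CW18}, since they are negatively curved at some point. The large simplices lie near one flat. So the theorem does not exclude straightenings subordinated to a well chosen open set, as in \cite{CW18}. Nor does it treat barycenters of Patterson--Sullivan measures.
\end{remark}

The mechanism is as follows. Negative Ricci curvature contracts one normal direction exponentially along a flat, and one expects a simplex of size $L$ near the flat to have thickness about $e^{-L}$. In our metric, however, geodesics with different directions are attracted to slightly different heights. The discrepancy is only polynomially small in $L$, and it is multiplied by the area of a large piece of the flat.

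Section \ref{sec:covers} proves the statements about amenable covers. The metric of Theorem \ref{thm:example} is built in Section \ref{sec:metric}, and its simplices are estimated in Section \ref{sec:volume}. Section \ref{sec:apps} derives the bounds on minimal volume and entropy, and gives a complete description of collapse for real analytic metrics.

\section{Amenable covers and minimal sets}\label{sec:covers}

Throughout, $M=X/\Ga$ is closed and nonpositively curved, and $X$ is its universal cover. For $1\neq\gamma\in\Ga$, let $\Min(\gamma)$ be the set on which the displacement of $\gamma$ is least. It is closed and convex, and it is the union of the axes of $\gamma$, which are mutually parallel \cite[II.6.8]{BH99}.

\begin{lem}\label{lem:min}
Let $x\in\Min(\gamma)$, and let $v$ be the unit tangent at $x$ to the axis through $x$. Then
\[
\Min(\gamma)\subset\exp_x(\ker R_v).
\]
Moreover, the minimal sets of the conjugates of finitely many nontrivial elements form a locally finite family.
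\end{lem}

\begin{proof}
Let $y=\exp_x w\in\Min(\gamma)$. The axes through $x$ and $y$ either coincide or bound a totally geodesic flat strip containing $[x,y]$. Hence $\inner{R_vw,w}=0$. Since $R_v$ is semidefinite, $w\in\ker R_v$.

For the second claim, the elements in question have bounded translation length. If the minimal set of one of them meets a given ball, then that element moves the center of the ball a bounded distance. Only finitely many elements of $\Ga$ do so.
\end{proof}

Every amenable subgroup $A<\Ga$ is finitely generated and virtually abelian \cite{BS87,AB98}. By the flat torus theorem \cite[II.7]{BH99}, $A$ preserves a flat $F_A$ on which a finite index subgroup of $A$ acts by translations. When $A$ is trivial, $F_A$ is a point. Consequently
\begin{equation}\label{eq:flat}
\text{each $1\neq\gamma\in A$ has a power $\gamma^a$, $a\geq1$, with $F_A\subset\Min(\gamma^a)$.}
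\end{equation}
Note that $\gamma^a\neq1$, because $\Ga$ is torsion free, and that $\Min(\gamma^a)\subset\Min(\gamma^{ab})$ for $b\geq1$.

Given points $x_i\in X$ and probability weights $t_i$, let $\bary(\sum t_i\delta_{x_i})$ be the unique minimizer of $\sum t_id^2(\cdot,x_i)$. It depends continuously and equivariantly on the data. It lies in every closed convex set that contains the $x_i$ with $t_i>0$.

The next proposition uses the equivariant nerve of a cover, as in the proof of the vanishing theorem by L\"oh and Sauer \cite{LS20}.

\begin{prop}\label{prop:push}
Let $N$ be a closed manifold, and suppose $f:N\to M$ admits an $f$-amenable cover of multiplicity at most $p$. Then there are finitely many nontrivial elements $\gamma_i\in\Ga$ such that, if $Z\subset M$ is the image of $\bigcup_i\Min(\gamma_i)$,
\[
f_*H_p(N;\R)\subset\operatorname{im}\big(H_p(Z;\R)\to H_p(M;\R)\big).
\]
\end{prop}

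\begin{proof}
Let $\widehat N\to N$ be the pullback of the covering $X\to M$, and let $\hat f:\widehat N\to X$ be the equivariant lift of $f$. Choose a partition of unity on $N$ with compact supports in the members of the cover. Lift it to a partition of unity $\{\rho_u\}$ on $\widehat N$, indexed by the components $u$ of the preimages of those members. The stabilizer $A_u$ of $u$ is conjugate to one of the groups $f_*\pi_1(U)$, so it is amenable.

Let $K$ be the simplicial complex whose simplices are the sets of indices $u$ for which the $\rho_u$ are simultaneously positive somewhere. It has dimension at most $p-1$. It has finitely many $\Ga$-orbits of simplices, since the supports are locally finite and $N$ is compact. The vertices of a simplex lie over distinct members of the cover. Hence the stabilizer of a simplex $\sigma$ fixes it pointwise and equals $\bigcap_{u\in\sigma}A_u$. The simplices with nontrivial stabilizer therefore form a subcomplex $K_0$.

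Set
\[
E=(K\times X)/\Ga,\qquad E_0=(K_0\times X)/\Ga .
\]
The equivariant map $((\rho_u),\hat f)$ shows that $f$ factors through the projection $E\to M$. Filter the pair $(E,E_0)$ by the skeleta of $K$. Each orbit of simplices $\sigma$ outside $K_0$ is free, and contributes one copy of $(\sigma\times X,\partial\sigma\times X)$. This pair has homology only in degree $\dim\sigma\leq p-1$. Thus $H_p(E,E_0;\R)=0$, and $H_p(E_0;\R)\to H_p(E;\R)$ is onto.

It remains to deform $E_0\to M$ into a set $Z$ of the stated form. Choose $A_u$-invariant flats $F_u$ as in \eqref{eq:flat}, equivariantly in $u$. Let $\pi_u:X\to F_u$ be the nearest point projection. Define
\[
\Phi:K_0\times X\to X,\qquad
\Phi\big((t_u),x\big)=\bary\Big(\sum_u t_u\,\delta_{\pi_u(x)}\Big).
\]
This map is continuous and equivariant. The geodesic homotopy from the projection onto $X$ to $\Phi$ is equivariant as well.

Let $\sigma$ be a simplex of $K_0$, and take a nontrivial element of its stabilizer. By \eqref{eq:flat}, it has a power $\gamma_\sigma\neq1$ with $F_u\subset\Min(\gamma_\sigma)$ for all $u\in\sigma$. Convexity gives
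\[
\Phi(\sigma\times X)\subset\Min(\gamma_\sigma).
\]
Taking one $\gamma_\sigma$ for each orbit of simplices of $K_0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Suppose such a cover exists, and apply Proposition \ref{prop:push} with $p=n$. Since $f_*[N]\neq0$ and $H_n(M\setminus\{\mathrm{pt}\};\R)=0$, we must have $Z=M$. So $X$ is covered by a locally finite family of minimal sets.

Let $x\in X$ be a point where the Ricci tensor is negative definite. The finitely many members of the family that contain $x$ cover a neighborhood of $x$. But $R_v\neq0$ for every unit vector $v$ at $x$. By Lemma \ref{lem:min}, each of these members lies in a smooth hypersurface. This is a contradiction.
\end{proof}

\begin{remark}\label{rem:split}
Without any Ricci hypothesis, the proof shows the following. If a manifold dominating $M$ has an $f$-amenable cover of multiplicity at most $n$, then $X$ is covered by a locally finite family of sets $\Min(\gamma)$ with nonempty interior. Indeed, the members of the family with nonempty interior have closed and dense union.
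\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:lower}(1)]
Suppose such a cover exists. By Lemma \ref{lem:min}, the set $Z$ of Proposition \ref{prop:push} is compact and lies in a countable union of smooth submanifolds of dimension at most $j$. Triangulate $M$ so that the dual $(\dim M-j-1)$-skeleton misses $Z$. This is possible by general position. The complement of that skeleton deformation retracts onto the $j$-skeleton. Since $p>j$, the map $H_p(Z;\R)\to H_p(M;\R)$ is zero. This contradicts $f_*[N]\neq0$.
\end{proof}

\section{A degenerate flat torus}\label{sec:metric}

Fix $n\geq7$ and put $k=n-2$. We first close the cusps of a hyperbolic manifold, following Schroeder \cite{Sch89}. We then change the metric near one of the resulting flat tori.

\subsection{Closing the cusps}

Let $\Ga(m)$ be the principal congruence subgroup of even level $m\geq4$ of the form
\[
2y_0y_n+y_1^2+\dots+y_{n-1}^2,
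\]
intersected with the orientation preserving isometry group of $\mathbb H^n$. The quotient $\mathbb H^n/\Ga(m)$ is an oriented manifold of finite volume.

Its cusps are tori, because an integral matrix of finite order that is congruent to the identity modulo $m$ is trivial. At the cusp given by the first basis vector, the translation lattice is the cubic lattice $m\Z^{n-1}$. Fix a family of disjoint horoballs invariant under the full integral group. Since $\Ga(m)$ is normal, the shortest translation on all of their boundaries tends to infinity with $m$.

Choose a smooth cutoff $\chi$ that equals $1$ on $[0,r_0]$ and $0$ on $[r_0+1,\infty)$, with derivatives bounded independently of $r_0$. Set
\[
\alpha(r)=\tfrac12(e^r-\chi e^{-r}),\qquad \beta(r)=\tfrac12(e^r+\chi e^{-r}).
\]
On $\R^2\times\R^k$, with polar coordinates $(r,\theta)$ on $\R^2$, consider
\begin{equation}\label{eq:fill}
dr^2+\alpha(r)^2d\theta^2+\beta(r)^2|dx|^2 .
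\end{equation}
Its curvature operator is diagonal, with entries
\[
-\frac{\alpha''}{\alpha},\qquad-\frac{\beta''}{\beta},\qquad
-\frac{\alpha'\beta'}{\alpha\beta},\qquad-\Big(\frac{\beta'}{\beta}\Big)^2 .
\]
For large $r_0$, these are all negative when $r>0$. At $r=0$ only the last one vanishes, and the Ricci tensor is negative definite there. For $r\geq r_0+1$, the metric is that of a hyperbolic cusp.

Take $m$ large, and in each cusp choose a primitive vector $\ell$ of the translation lattice $\Lambda$. Cut the cusp at the horosphere on which $\ell$ has length $\pi e^{r_0+2}$. Glue in the quotient of $\{r\leq r_0+2\}$ by $\Lambda/\Z\ell$, identifying $\ell$ with one full turn in $\theta$. The result is a closed oriented manifold satisfying Theorem \ref{thm:example}(1).

In the cubic cusp, choose $\ell$ along a coordinate axis. Then $\Lambda/\Z\ell$ acts trivially on the $\R^2$ factor. Near this core, the manifold is a disc in $\mathbb H^2$ times a torus $T^k$, with metric
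\begin{equation}\label{eq:core}
g_{\mathbb H^2}+\cosh^2r\,|dx|^2 .
\end{equation}

\subsection{Changing the metric near the core}

Use Fermi coordinates $(s,z)$ on $\mathbb H^2$, centered at $r=0$. Thus
\[
g_{\mathbb H^2}=ds^2+\cosh^2s\,dz^2,\qquad \cosh r=\cosh s\cosh z .
\]
Set
\[
\psi=\tfrac14s^2+z^4,\qquad \psi_h=\psi+hsz^3 .
\]

\begin{lem}\label{lem:germ}
There is a neighborhood of the origin on which, for all $|h|\leq\frac12$, we have $\Hess\psi_h>0$ and $\inner{\nabla\psi_h,\nabla\psi}>0$ except at the origin.
\end{lem}

\begin{proof}
The components of the Hessian are
\[
(\Hess\psi_h)_{ss}=\tfrac12,\qquad (\Hess\psi_h)_{sz}=O(z^2),
\]
\[
(\Hess\psi_h)_{zz}=12z^2+6hsz+\tfrac12s^2+O\big((s^2+z^2)^2\big).
\]
The quadratic part of the last entry is positive definite, uniformly in $h$. This proves the first claim. For the second,
\[
\inner{\nabla\psi_h,\nabla\psi}=\tfrac14s^2+\tfrac h2sz^3+16z^6+o(s^2+z^6),
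\]
and the leading part is a positive definite quadratic form in $(s,z^3)$.
\end{proof}

Fix a small radius $\rho$, so that Lemma \ref{lem:germ} applies on $\{r\leq\rho\}$ and $1+\psi<\cosh r$ on $\{r=\rho\}$. Choose $c_0>1$ so close to $1$ that $c_0(1+\psi)<\cosh r$ on that circle.

Let $\varphi$ be a regularized maximum of $c_0(1+\psi)$ and $\cosh r$ on the disc. It equals the first function near the origin and the second near the boundary. Its Hessian dominates a convex combination of their Hessians, so it is positive definite away from the origin. In particular, $\nabla\varphi\neq0$ away from the origin.

Let $\eta$ be a cutoff that equals $1$ near the origin and is supported where $\varphi=c_0(1+\psi)$. Put
\[
\varphi_1=\varphi+c_0h\,\eta\,sz^3,\qquad \varphi_2=\dots=\varphi_k=\varphi .
\]
For a sufficiently small $h>0$, which we now fix, we have
\begin{equation}\label{eq:pos}
\Hess\varphi_i>0,\qquad \inner{\nabla\varphi_i,\nabla\varphi_j}>0
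\qquad\text{away from the origin.}
\end{equation}
Near the origin this is Lemma \ref{lem:germ}. On the rest of the disc it follows by compactness.

Replace \eqref{eq:core} on $\{r\leq\rho\}$ by
\begin{equation}\label{eq:metric}
g_{\mathbb H^2}+\sum_{i=1}^k\varphi_i^2\,dx_i^2 ,
\end{equation}
and call the resulting closed manifold $M$. The curvature operator of \eqref{eq:metric} is block diagonal. Its blocks are
\[
\begin{array}{ll}
-1 & \text{on }\Lambda^2T\mathbb H^2,\\[2pt]
-\varphi_i^{-1}\Hess\varphi_i & \text{on }T\mathbb H^2\wedge\partial_{x_i},\\[2pt]
-(\varphi_i\varphi_j)^{-1}\inner{\nabla\varphi_i,\nabla\varphi_j} & \text{on }\partial_{x_i}\wedge\partial_{x_j}.
\end{array}
\]
By \eqref{eq:pos}, it is negative definite off the core and nonpositive on the core. On the core, the Ricci tensor is diagonal. Its eigenvalues are $-1-k/2$ in the $s$ direction, $-1$ in the $z$ direction, and $-1/2$ in each $x_i$ direction. This proves Theorem \ref{thm:example}(1).

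From now on we rescale the coordinates $x_i$ by $c_0$, so that near the core
\begin{equation}\label{eq:phi}
\varphi_1=1+\psi_h,\qquad \varphi_2=\dots=\varphi_k=1+\psi .
\end{equation}
There $\psi$ is convex as a function on the total space. Indeed, its Hessian on $\partial_{x_i}$ is $\varphi_i\inner{\nabla\varphi_i,\nabla\psi}\geq0$, and there are no mixed terms. For small $\tau$, the set $\{\psi\leq\tau\}\times\R^k$ is therefore complete, simply connected and locally convex. It embeds isometrically as a convex subset of the universal cover $X$ \cite[II.4.14]{BH99}.

\section{Estimating the volume}\label{sec:volume}

\begin{defn}
Let $q_0,\dots,q_j\in X$. The \emph{geodesic simplex} on these vertices is defined inductively. It sends $((1-t)a,t)\in\Delta^j$ to the point at time $t$ on the geodesic, parametrized by $[0,1]$, that runs from the image of $a\in\Delta^{j-1}$ to $q_j$. The \emph{center of mass simplex} is $a\mapsto\bary(\sum a_i\delta_{q_i})$. The \emph{volume} of an $n$-simplex is the integral of the absolute value of its Jacobian.
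\end{defn}

By the area formula, the volume of a simplex is at least the volume of its image. We bound the latter from below.

Let $0<\eps\leq1$, let $L$ be large, and put
\[
\lambda=\eps/L,\qquad D=\{\psi\leq16\lambda^4\}\times\R^k\subset X .
\]
On the convex set $D$ we have
\begin{equation}\label{eq:sizes}
|z|\leq2\lambda,\qquad |s|\leq8\lambda^2,\qquad \varphi_i=1+O(\lambda^4).
\end{equation}
Introduce the rescaled coordinates
\[
\xi=x/L,\qquad \zeta=z/\lambda,\qquad Y=(\xi,\zeta)\in\R^{n-1},\qquad S=s/\lambda^3 .
\]
In them, the volume form is $(1+O(\lambda^4))\,L^k\lambda^4\,dY\,dS$, and
\begin{equation}\label{eq:density}
L^k\lambda^4=\eps^4L^{n-6}.
\end{equation}
For $0\neq v\in\R^k$, define
\[
H(v)=-2h\,v_1^2/|v|^2 .
\]
Below, constants in $O(\cdot)$ do not depend on $\eps$ or $L$. The symbol $o(1)$ denotes a quantity that tends to zero uniformly as $L\to\infty$ with $\eps$ fixed.

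\begin{lem}\label{lem:geod}
Fix $b>2$. Let $(x,z,s):[0,1]\to D$ be a geodesic, and suppose that $v=x(1)-x(0)$ has $|v|\leq bL$. Then
\begin{equation}\label{eq:linear}
\dot\xi=\xi(1)-\xi(0)+o(1),\qquad \dot\zeta=\zeta(1)-\zeta(0)+O(\eps^2).
\end{equation}
If also $|v|\geq L/b$, then
\begin{equation}\label{eq:height}
S(t)=H(v)\zeta(t)^3+o(1)\qquad\text{for }t\in[1/b,\,1-1/b],
\end{equation}
and
\begin{equation}\label{eq:slope}
\dot S(0)=-\frac{|v|}{\sqrt2}\big(S(0)-H(v)\zeta(0)^3\big)+O(1).
\end{equation}
\end{lem}

\begin{proof}
The momenta $\varphi_i^2\dot x_i$ are constant. By \eqref{eq:sizes}, $\dot x_i=v_i(1+O(\lambda^4))$. This gives the first estimate in \eqref{eq:linear}. The other geodesic equations are
\begin{align}
\frac{d}{dt}\big(\cosh^2s\,\dot z\big)&=\sum_i\varphi_i\,\partial_z\varphi_i\,\dot x_i^2,\label{eq:z}\\
\ddot s&=\sinh s\cosh s\,\dot z^2+\sum_i\varphi_i\,\partial_s\varphi_i\,\dot x_i^2 .\label{eq:s}
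\end{align}

By \eqref{eq:phi} and \eqref{eq:sizes}, the right side of \eqref{eq:z} is $O(\lambda^3L^2)=O(\eps^2\lambda)$. Since $\cosh^2s=1+O(\lambda^4)$, integration gives
\[
\dot z=z(1)-z(0)+O(\eps^2\lambda).
\]
This is the second estimate in \eqref{eq:linear}, and it shows that $\dot z=O(\lambda)$. The geodesic has speed $O(L)$, so $\dot s=O(L)$. Then \eqref{eq:z} gives $\ddot z=O(\lambda)$. Hence the first two derivatives of $z^3$ are $O(\lambda^3)$.

We have $\partial_s\varphi_1=s/2+hz^3$, and $\partial_s\varphi_i=s/2$ for $i\geq2$. So \eqref{eq:s} becomes
\[
\ddot s=\tfrac12|v|^2s+hv_1^2z^3+O(\lambda^4).
\]
Put $u=s-H(v)z^3$ and $\mu=|v|/\sqrt2$. Then
\[
\ddot u=\mu^2u+O(\lambda^3),\qquad u=O(\lambda^2).
\]
Solving this equation with its boundary values gives
\[
u(t)=u(0)\frac{\sinh\mu(1-t)}{\sinh\mu}+u(1)\frac{\sinh\mu t}{\sinh\mu}+e(t),
\]
where $e=O(\lambda^3/\mu^2)$ and $\dot e(0)=O(\lambda^3/\mu)$. Now $\mu\geq L/(b\sqrt2)$, while $\lambda$ is only polynomially small in $L$. Therefore $u=o(1)\lambda^3$ on $[1/b,1-1/b]$, and $\dot u(0)=-\mu u(0)+O(\lambda^3)$ for large $L$. Dividing by $\lambda^3$ gives \eqref{eq:height} and \eqref{eq:slope}.
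\end{proof}

In both parts of the next proof, we fix points $Y_j=(\xi_j,\zeta_j)\in\R^k\times[1,2]$ for $0\leq j\leq n$. The vertex $q_j\in D$ is the point with $Y=Y_j$ and $S=0$. Both kinds of simplices then lie in $D$ and have diameter $O(L)$. By \eqref{eq:density}, it suffices to find $\eps$ such that, for all large $L$, the image in the coordinates $(Y,S)$ contains a fixed open set.

\begin{proof}[Proof of Theorem \ref{thm:example}(2)]
\emph{Geodesic simplices.} Let $Y_0,\dots,Y_{n-1}$ span a nondegenerate simplex in $\R^{n-1}$. Choose an interior point $Y^*=(\xi^*,\zeta^*)$ with $\xi^*\neq\xi_{n-1}$. A generic choice of $Y_n$ has the following properties:
\begin{itemize}
\item $Y^*$ is not in the convex hull of any $n-1$ of the points $Y_j$;
\item $\xi_n\neq\xi^*$ and $H(\xi_n-\xi^*)\neq H(\xi_{n-1}-\xi^*)$.
\end{itemize}
For $Y=(\xi,\zeta)$ near $Y^*$, put
\[
S_1(Y)=H(\xi_{n-1}-\xi)\zeta^3,\qquad S_2(Y)=H(\xi_n-\xi)\zeta^3 .
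\]
Choose a small closed ball $B$ about $Y^*$ that misses all the convex hulls above, and on which $\xi\neq\xi_{n-1},\xi_n$. Shrinking $B$, we can find a closed interval $I$ of positive length that lies strictly between $S_1(B)$ and $S_2(B)$.

Let $\sigma$ be the geodesic simplex on $q_0,\dots,q_n$. Applying \eqref{eq:linear} at each coning step gives
\begin{equation}\label{eq:affine}
Y(\sigma(a))=\sum_ja_jY_j+O(\eps^2)+o(1)
\end{equation}
uniformly on $\Delta^n$. Fix $\eps$ small and take $L$ large.

Suppose that $a\in\partial\Delta^n$ and $Y(\sigma(a))\in B$. By \eqref{eq:affine} and the choice of $B$, the point $a$ lies in a facet, and its $n$ barycentric coordinates in that facet are bounded below by a fixed positive constant. Thus $\sigma(a)$ lies on a geodesic ending at the last vertex of the facet, at a time bounded away from $0$ and $1$. That vertex is $q_{n-1}$ for the facet $\{a_n=0\}$, and $q_n$ for every other facet.

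By \eqref{eq:linear}, the vector $v$ of this geodesic has length comparable to $L$. Its direction is that of $\xi_{n-1}-\xi$ or $\xi_n-\xi$ respectively, up to $o(1)$. So \eqref{eq:height} gives
\[
S(\sigma(a))=
\begin{cases}
S_1(Y(\sigma(a)))+o(1)&\text{on the facet }\{a_n=0\},\\
S_2(Y(\sigma(a)))+o(1)&\text{on all other facets.}
\end{cases}
\]

Now take $P=(Y',S')\in B\times I$, and consider the vertical ray from $P$ in the direction of $S_1(Y')$. It misses the images of all facets other than $\{a_n=0\}$. It contains every point of the image of that facet lying over $Y'$. The winding number of $\sigma|_{\partial\Delta^n}$ about $P$ is therefore, up to sign, the degree over $Y'$ of $Y\circ\sigma$ on $\{a_n=0\}$. By \eqref{eq:affine}, this degree is $\pm1$. Hence the image of $\sigma$ contains $B\times I$.

\medskip
\emph{Center of mass simplices.} Let $e_1,\dots,e_k$ be the standard basis of $\R^k$. Take
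\[
Y_0=(e_1,1),\quad Y_1=(-e_1,1),\quad Y_2=(e_2,1),\quad Y_3=(-e_2,1),
\]
together with $Y_j=(e_{j-1},1)$ for $4\leq j\leq n-1$, and $Y_n=(e_2,2)$. These points affinely span $\R^{n-1}$. Their only affine relation is $Y_0+Y_1=Y_2+Y_3$.

Write $Y(a)=(\xi(a),\zeta(a))=\sum a_jY_j$ and $w_j(a)=\xi_j-\xi(a)$. Near the point $a^*=(\frac14,\frac14,\frac14,\frac14,0,\dots,0)$, none of the $w_j$ vanishes. So the map
\[
\Psi(a)=\left(Y(a),\ \zeta(a)^3\,\frac{\sum_ja_j|w_j(a)|\,H(w_j(a))}{\sum_ja_j|w_j(a)|}\right)
\]
is smooth there. The fiber of $Y$ through $a^*$ is the line
\[
\big(\tfrac t2,\tfrac t2,\tfrac{1-t}2,\tfrac{1-t}2,0,\dots,0\big),
\]
and along it the last coordinate of $\Psi$ equals $-2ht$. Thus $d\Psi$ is invertible at $a^*$. It follows that $\Psi$ is an embedding on some closed ball $B'$ near $a^*$ in the interior of $\Delta^n$.

The center of mass with weights $a$ satisfies $\sum_ja_j\dot\gamma_j(0)=0$, where $\gamma_j:[0,1]\to D$ is the geodesic from it to $q_j$. By \eqref{eq:linear}, the first $n-1$ components of this equation give
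\[
\xi=\xi(a)+o(1),\qquad \zeta=\zeta(a)+O(\eps^2).
\]
For $a\in B'$, the vectors $v_j=L(w_j(a)+o(1))$ all have length comparable to $L$. By \eqref{eq:slope}, the last component gives
\[
\sum_ja_j|v_j|\big(S-H(v_j)\zeta^3\big)=O(1).
\]
So on $B'$, the center of mass simplex is uniformly within $O(\eps^2)+o(1)$ of $\Psi$ in the coordinates $(Y,S)$. For small fixed $\eps$ and large $L$, homotopy invariance of degree shows that its image contains a fixed ball inside $\Psi(B')$.
\end{proof}

\section{Applications}\label{sec:apps}

We finish the proofs of Theorems \ref{thm:main} and \ref{thm:lower} by producing amenable covers from metrics of small volume. Covers of this kind go back to Gromov \cite{Gro82}. Their use for entropy follows Babenko and Sabourau \cite{BaS}.

Let $N$ have dimension $p$, where $p=n$ in Theorem \ref{thm:main}. Guth \cite{Gut17} proved that there is $\eps_p>0$ with the following property. If all balls of radius $R$ in $(N,g)$ have volume at most $\eps_pR^p$, then the Urysohn $(p-1)$-width of $(N,g)$ is at most $R$. Apply this with
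\[
R=(\Vol(g)/\eps_p)^{1/p}.
\]
We obtain a map to a $(p-1)$-complex whose fibers have diameter at most $2R$. Pull back the open stars of a fine subdivision, and pass to components and a finite subcover. The result is a finite cover $\mathcal U$ of $N$ by connected open sets of diameter at most $3R$, with multiplicity at most $p$. By part (1) of the two theorems, $\mathcal U$ is not $f$-amenable.

\subsection{Minimal volume}

Kapovitch and Wilking \cite{KW11} proved that there is $\delta_p>0$ such that, if $\Ric_g\geq-(p-1)$, then for every $x$ the image of $\pi_1(B(x,\delta_p))$ in $\pi_1(N)$ is virtually nilpotent. If $3R<\delta_p$, the cover $\mathcal U$ would be $f$-amenable. Hence
\[
\Vol(g)\geq\eps_p(\delta_p/3)^p .
\]
This proves part (2) of Theorems \ref{thm:main} and \ref{thm:lower}.

For real analytic metrics we obtain a complete description of collapse, together with a gap.

\begin{cor}
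Let $M$ be a closed oriented real analytic $n$-manifold of nonpositive curvature. If its universal cover has a Euclidean de Rham factor, then $\Minvol(M)=0$. Otherwise, every closed oriented manifold $N$ with a map of nonzero degree to $M$ satisfies $\Minvol_{\Ric}(N)\geq c(n)>0$.
\end{cor}

\begin{proof}
Deck transformations preserve the splitting of $X$ into its Euclidean factor and the complementary factor. Scaling down the Euclidean factor therefore gives metrics on $M$ with bounded curvature and with volume tending to zero.

Conversely, suppose that some such $N$ violates the bound just proved. Then it has an $f$-amenable cover of multiplicity at most $n$. By Remark \ref{rem:split}, some $\Min(\gamma)$ with $\gamma\neq1$ has nonempty interior. The displacement function of $\gamma$ is analytic, so it is constant. Hence $X=\Min(\gamma)$ splits off a line.
\end{proof}

\subsection{Minimal entropy}

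Breuillard's uniform Tits alternative \cite{Bre08} gives a number $N_d$ with the following property. If $\Sigma$ is a finite symmetric subset of $\GL_d$ of a field, containing the identity, then either $\langle\Sigma\rangle$ is virtually solvable or $\Sigma^{N_d}$ contains two free generators of a free group.

Choose $U\in\mathcal U$ with $f_*\pi_1(U)$ nonamenable, and a base point $x\in U$. Any loop in $U$ can be cut into short arcs, and the endpoints of these arcs can be joined to $x$ by minimizing geodesics in $N$. So the image of $\pi_1(U,x)$ lies in the subgroup of $\pi_1(N,x)$ generated by loops of length at most $7R$.

Let $\Sigma\subset\Ga$ be the image of the finite set of classes of such loops. The group $\langle\Sigma\rangle$ is nonamenable, so it is not virtually solvable. Thus $\pi_1(N,x)$ contains two free generators of a free subgroup, represented by loops of length at most $7RN_d$. It follows that $h(g)\geq(\log2)/(7RN_d)$, and hence
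\[
h(g)\Vol(g)^{1/p}\geq\frac{\eps_p^{1/p}\log2}{7N_d}.
\]
This proves part (3) of Theorems \ref{thm:main} and \ref{thm:lower}.

Linearity was used only to get a uniform lower bound on the growth of the nonamenable subgroups of $\Ga$. We do not know whether that bound holds for every closed nonpositively curved manifold.

\end{document}
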